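\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage[colorlinks]{hyperref}

\setenumerate{label=(\alph*),itemsep=1pt,topsep=2pt}
\setitemize{itemsep=1pt,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\dd}{\mathinner{\ldotp\ldotp}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\Occ}{\mathit{Occ}}
\newcommand{\Det}{\mathcal{E}}
\newcommand{\Dis}{\mathcal{D}}
\newcommand{\Exit}{\mathcal{F}}
\newcommand{\Split}{\mathsf{Split}}

\title{Separating Words with $n^{o(1)}$ States by Hierarchical Sampling}
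\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the separating words problem of Goral\v{c}\'{\i}k and Koubek (ICALP 1986), which asks how many states a deterministic finite automaton needs in order to tell apart two distinct words of length at most $n$.
Robson (IPL, 1989) showed that $\tilde{\Oh}(n^{2/5})$ states suffice, and Chase (STOC 2021) improved this to $\tilde{\Oh}(n^{1/3})$.
Our main result is that $n^{\Oh(1/\log\log n)}$ states suffice, so the answer is not polynomial in $n$.
As an application, every non-trivial identity of the full transformation semigroup on $k$ points has length $k^{\Omega(\log\log k)}$.

The proof is combinatorial. Its strategy resembles that of the internal pattern matching structure of Kociumaka, Radoszewski, Rytter, and Wale\'n: choose samples on a geometric hierarchy of scales so that their matches are sparse, and treat the only obstruction, runs, separately.
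Our samples consist of few scattered letters. An automaton verifies them with the help of automata built for the previous scale, and all scales share a single counter modulo a prime.
\end{abstract}

\section{Introduction}
In this paper, we study how well a small automaton can distinguish two long words.
A deterministic finite automaton (DFA) \emph{separates} words $x$ and $y$ if it accepts one of them and rejects the other; equivalently, the two words lead it to different states.
The automaton may depend on both words.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textsc{Separating Words}\\
Determine the growth of $\sep(n)$, the least $k$ such that every two distinct words of length at most $n$ are separated by a DFA with at most $k$ states.
\end{minipage}}
\end{center}

The size of the alphabet does not matter once it has two letters, and words of different lengths are separated by counting letters modulo a prime of order $\Oh(\log n)$; see~\cite{DESW}.
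We therefore work with binary words of equal length.

\subsection{Main Result}
The problem was posed by Goral\v{c}\'{\i}k and Koubek~\cite{GK}, who proved $\sep(n)=o(n)$.
Robson~\cite{Robson89} obtained the bound $\Oh(n^{2/5}\log^{3/5}n)$.
Three decades later, Chase~\cite{Chase} proved $\sep(n)=\Oh(n^{1/3}\log^7 n)$; to our knowledge, the exponent $\frac13$ has not been improved since.
The best lower bound is $\Omega(\log n)$~\cite{DESW}.
We show that the exponent is zero.

\begin{theorem}[Main result]\label{thm:main}
$\sep(n)\le n^{\Oh(1/\log\log n)}$. In particular, $\sep(n)=\Oh(n^{\varepsilon})$ for every constant $\varepsilon>0$.
\end{theorem}

Theorem~\ref{thm:main} does not determine the order of $\sep(n)$. Whether $\Oh(\log n)$ states, or even $\log^{\Oh(1)}n$ states, suffice remains open.

\subsection{Application to Semigroup Identities}
An \emph{identity} of a semigroup is a pair of distinct words that evaluate to the same element under every substitution of elements for letters.
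The two sides of an identity of the semigroup $\mathcal{T}_k$ of all maps on $k$ points cannot be separated with $k$ states; see Bulatov, Karpova, Shur, and Startsev~\cite{BKSS}.
Chase's theorem thus implies that identities of $\mathcal{T}_k$ have length at least $k^{3-o(1)}$.
Inverting the bound of Theorem~\ref{thm:main} gives a superpolynomial bound.

\begin{corollary}
Every identity of $\mathcal{T}_k$ has length $k^{\Omega(\log\log k)}$.
\end{corollary}

\subsection{Related Work}
Demaine, Eisenstat, Shallit, and Wilson~\cite{DESW} survey the problem and solve several special cases.
Robson~\cite{Robson96} showed that $\Oh(\sqrt n)$ states suffice if every letter must act as a permutation. Our automata are not of this kind, and we do not improve that bound.

The automata of Robson~\cite{Robson89} and Chase~\cite{Chase} keep the current position modulo a prime $r$ and look for a non-periodic pattern at positions in one residue class.
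Robson chooses $r$ so that it divides no distance between the relevant occurrence and the other ones; we borrow this idea.
Chase counts the occurrences and analyzes the counts with complex analysis.
In both constructions, the pattern is spelled out by the states, so its length cannot exceed the size of the automaton.

\subsection{Technical Contributions}
We build automata that stop at a prescribed position of a known word.
If they can do so in all words of length $X$, we obtain automata for words that are longer by a factor $G=n^{\Theta(1/\log\log n)}$.
Every level of this induction uses the same counter modulo a prime $r\approx G^7$, and the remaining memory stays far below $G$.

\paragraph{Verifying Scattered Samples}
As in Vishkin's deterministic sampling~\cite{Vishkin}, we replace a long pattern by a \emph{sample} of a few of its letters.
To read a distant letter, we run an automaton from the previous level.
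On a word other than the intended one, that automaton may stop at a wrong place, so we check the elapsed time modulo a small random prime, in the manner of Karp--Rabin fingerprints~\cite{KR}.
Such a check fails with constant probability.
We make the error negligible by verifying many samples one after another, which increases the number of states only additively (Section~\ref{sec:detect}).

\paragraph{Hierarchy of Samples}
It remains to find many nearby samples that all have few matches.
The data structure of Kociumaka, Radoszewski, Rytter, and Wale\'n~\cite{KRRW}, based on the synchronizing sets of Kempa and Kociumaka~\cite{KK}, selects samples on geometrically growing scales so that they are sparse at each scale outside of periodic regions.
Our hierarchy is organized similarly, but their samples are whole fragments, which our automata cannot store, so we need a different selection rule (Section~\ref{sec:hierarchy}).
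If a sample has many matches close to each other, then either they lie in a run or each of them can be given one more letter that halves the number of matches, as in~\cite{Vishkin}.
In the latter case, the place where the sample fails becomes a new intermediate stop, with better samples.
The selection does not depend on $r$, which is why almost every prime works at all levels simultaneously.

\paragraph{Runs}
A small automaton cannot stop deep inside a long run, but it can recognize where the run ends, and it can check a letter inside the run by checking all positions of an arithmetic progression.
We develop these tools in Sections~\ref{sec:runs} and~\ref{sec:finish}.

\section{Strings, Periodicity, and Machines}\label{sec:prelim}
Positions in a word $w$ are numbered from $0$. We write $w[a\dd b)$ for the fragment $w[a]\cdots w[b-1]$ and $w[a\dd)$ for the suffix starting at $a$. The same brackets denote intervals of integers. Logarithms are binary.

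We fix a sufficiently large $n$; all words have length at most $n$. We set
\[
t=\lfloor c\log\log n\rfloor,\qquad G=\lceil n^{1/t}\rceil,\qquad E=G^3,\qquad R=G^7,\qquad f=2^{t+1},
\]
as well as $B_0=(2\log n+4)^{t+1}$ and $B_i=B_{i-1}^{\,C}$ for $i\in[1\dd t]$.
Here, $C$ is a sufficiently large absolute constant, and the constant $c>0$ is small enough that $C^t\le\sqrt{\log n}$.
Then $\log B_t=\Oh(\sqrt{\log n}\,(\log\log n)^2)$, and hence
\begin{equation}\label{eq:small}
f\le B_0\le B_t\qquad\text{and}\qquad B_t^{\Oh(t)}=G^{o(1)}.
\end{equation}
A \emph{random prime} is drawn uniformly from the first $2\lceil\log n\rceil$ primes.
It is at most $B_0$, and it divides a fixed non-zero integer of absolute value at most $n$ with probability at most $\frac12$.

\subsection{Periodic Structures}
A \emph{run} of a word $v$ is a fragment $v[\alpha\dd\beta)$ whose smallest period $\pi$ is at most half its length and which cannot be extended in either direction with period $\pi$.
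The following are standard consequences of the periodicity lemma of Fine and Wilf~\cite{FW}; see~\cite[Section 2]{KRRW}.

\begin{fact}\label{fct:overlap}
Distinct runs with periods $\pi$ and $\pi'$ share fewer than $\pi+\pi'$ positions.
If $u$ is primitive, then every factor of $u^\infty$ with a period smaller than $|u|$ is shorter than $2|u|$.
\end{fact}

A word is \emph{tame} if it has no suffix $u^E$ with non-empty $u$, and \emph{wild} otherwise. Suffixes of tame words are tame.
The \emph{reach} of a non-empty word is the length of its longest tame proper prefix.
A run $v[\alpha\dd\beta)$ with period $\pi$ is \emph{long} if $\beta-\alpha\ge E\pi$, and its \emph{core} is then the interval $[\alpha+E\pi\dd\beta]$.
Thus, $v[0\dd h)$ is wild if and only if $h$ belongs to a core, in which case position $h-1$ belongs to the corresponding run.

\begin{lemma}\label{lem:wild}
Let $J$ be a non-empty interval such that $v[0\dd h)$ is wild for all $h\in J$.
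\begin{enumerate}
\item The interval $J$ is covered by at most $f$ cores.
\item Among the long runs whose cores meet $J$, consider one with the largest period $\pi$. It contains the last $\lceil E\pi/2\rceil$ positions of $v[0\dd\min J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The \emph{class} of a long run with period $\pi$ is $\lfloor\log_G\pi\rfloor\in[0\dd t]$.
We show by induction on $d$ that an interval covered by cores of classes below $d$ is covered by at most $2^d-1$ of them. The case of $d=0$ is trivial.

Consider two long runs of class $d$, and let $\pi'$ be the period of the one that starts later.
They share fewer than $(G+1)\pi'$ positions, and neither contains the other, so the later core begins more than $E\pi'/2+1$ after the earlier one ends.
Now let $J'$ be covered by cores of classes at most $d$, and suppose that two cores of class $d$ meet $J'$; take two consecutive ones.
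The $\lfloor E\pi'/2\rfloor$ integers just before the later core lie in $J'$ and are covered by lower classes, hence by at most $f$ cores of lower classes.
By Fact~\ref{fct:overlap}, each of these contains fewer than $2\pi'$ of those integers, which contradicts~\eqref{eq:small}.
So at most one core of class $d$ meets $J'$. Removing it leaves at most two intervals, to which the inductive hypothesis applies.

(b) Let $v[\alpha\dd\beta)$ be the run and $h_0=\min J$; note that $\beta\ge h_0$.
The integers in $[\max(h_0,\alpha+1)\dd\alpha+E\pi)$ lie in $J$ and, by (a), are covered by at most $f$ cores of other runs, of periods at most $\pi$.
By Fact~\ref{fct:overlap}, there are at most $2f\pi$ such integers. Hence, $h_0-\alpha\ge(E-2f)\pi\ge \lceil E\pi/2\rceil$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $v$ have reach $g\le|v|-2$. There is a fragment $v[\alpha\dd\beta)$ with $\alpha\le g<\beta<|v|$ and with smallest period $\pi\le 2(g+1)/E$ such that:
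\begin{enumerate}
\item $v[\beta\dd|v|-1)$ is covered by at most $f$ fragments with periods smaller than $\pi$;
\item for every $s\in[0\dd|v|)$, the reach of $v[s\dd)$ is at most $\max(\beta-s,6\pi)$;
\item if $v$ is tame, then $v[\beta]\ne v[\beta-\pi]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the word $v[0\dd|v|-1)$ and let $v[\alpha\dd\beta)$ be the run of Lemma~\ref{lem:wild}(b) for $J=(g\dd|v|)$. This gives the bounds on $\alpha$, $\beta$, and $\pi$.
If $J'=(\beta\dd|v|)$ is non-empty, let $\pi'\le\pi$ be the largest period of a long run whose core meets $J'$.
By Lemma~\ref{lem:wild}(b), that run shares at least $\min(E\pi'/2-1,E\pi)$ positions with $v[\alpha\dd\beta)$, so Fact~\ref{fct:overlap} yields $E\pi'\le6\pi$.
Now (a) follows from Lemma~\ref{lem:wild}(a), and (b) holds because every prefix with length in $J'$ ends with an $E$th power of length at most $6\pi$.
If (c) failed, the run would extend to the end of $v$, making $v$ wild.
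\end{proof}

\subsection{Machines}
Let $r$ be a prime in $[R\dd2R]$. \emph{Time} $h$ is the moment when $h$ letters have been read, and its \emph{phase} is $h\bmod r$.
A \emph{machine} of \emph{width} $w$ has a \emph{register} with $w$ possible values.
Upon reading a letter, it updates the register and may emit a \emph{signal}; both actions depend only on the phase, the register, and the letter.
A machine of width $w$ is thus a DFA with $rw$ states.
A machine designed for a word read from time $0$ can be used for an occurrence of that word at any fixed time, by renumbering the phases.

Machines share the phase. Running them side by side multiplies the widths, and starting one at the signal of another adds the widths.
A \emph{timer} modulo $q$ counts letters modulo $q$ and has width $q$.
We need machines of three kinds.

\begin{definition}
A \emph{locator} for a non-empty word $v$ is a machine whose first signal on $v$ is at time $|v|$.
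\end{definition}

\begin{definition}
A \emph{$B$-probe} for a word $v$ with last position $b$ is a random machine of width at most $B$ with the following property.
If $y$ has prefix $v$, and $y'$ satisfies $|y'|=|y|$ and $y'[b]\ne v[b]$, then the registers after reading $y$ and $y'$ differ with probability at least $1/B$.
\end{definition}

\begin{definition}
A \emph{beacon} for an interval $[z_0\dd z_1]\subseteq[1\dd|T|]$ in a word $T$ is a machine that, reading $T$ from \emph{any} initial register, signals at time $z_0$ and at no time in $(z_0\dd z_1]$.
\end{definition}

\subsection{The Inductive Statement}
\begin{proposition}\label{prp:main}
The following statements hold for every $i\in[0\dd t]$. In each of them, at most $B_iG^6$ primes $r\in[R\dd 2R]$, depending on the word, are excluded.
\begin{enumerate}
\item Every non-empty tame word of reach at most $G^i$ has a locator of width at most $B_i$.
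\item Every non-empty word of reach at most $G^i$ has a $B_i$-probe.
\item If $|T|\le G^i$, then $[1\dd|T|]$ is covered by at most $B_i$ intervals, chosen independently of $r$. Each of them is either $[\alpha\dd\beta]$ for a long run $T[\alpha\dd\beta)$, or a \emph{zone}, which has a beacon of width at most $B_i$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $|x|=|y|\le n\le G^t$ and $x[b]\ne y[b]$.
There are $\Omega(G^7/\log n)>B_tG^6$ primes in $[R\dd2R]$, so $x[0\dd b]$ has a $B_t$-probe for some $r$.
At least one outcome of this random machine separates $x$ and $y$, and it has at most $2RB_t=n^{\Oh(1/t)}$ states.
\end{proof}

The rest of the paper proves Proposition~\ref{prp:main}.
For $i=0$, the words have length at most $2$ and the phase identifies their positions, so the claims are immediate.
From now on, we fix $i\ge1$, assume the proposition for $i-1$, and write
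\[B=B_{i-1}\qquad\text{and}\qquad X=G^{i-1}.\]
A quantity is \emph{small} if it is $B^{\Oh(1)}$, with an absolute constant in the exponent.
A statement holds for \emph{almost all} $r$ if it fails for at most $B^{\Oh(1)}G^6$ primes.
We apply the inductive hypothesis only to a small number of words, none of which depends on $r$.
It then suffices to obtain small widths, covers, and inverse probabilities for almost all $r$, because $B_i=B^C$.

\section{Detecting Samples}\label{sec:detect}
We first turn locators and probes into tests that remain meaningful on unintended input.

\begin{lemma}\label{lem:tester}
Let $y$ be a tame word of reach at most $X$, and let $b\in[0\dd|y|)$.
For almost all $r$, there are a locator $\mathcal{L}$ for $y$, not depending on $b$, and a random machine of small width, the \emph{tester} for $(y,b)$, such that:
\begin{enumerate}
\item the tester can \emph{accept} only at the first signal of $\mathcal{L}$, and only at a time congruent to $|y|$ modulo $r$;
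\item it always accepts $y$;
\item on a word $z$ for which the first signal of $\mathcal{L}$ is not at time $|y|$, or for which $z[b]\ne y[b]$, it accepts with probability at most $1-\frac1{2B}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The reach of $y[0\dd b]$ is at most $X$. We run $\mathcal{L}$, a $B$-probe for $y[0\dd b]$, and a timer modulo a random prime.
At the first signal of $\mathcal{L}$, we accept if the phase, the timer, and the register of the probe are the same as after reading $y$.
A signal at a wrong time is rejected by the timer with probability at least $\frac12$.
If the time is right and $z[b]\ne y[b]$, then the probe causes rejection with probability at least $1/B$.
\end{proof}

\begin{corollary}\label{cor:disc}
Let $y,y'$ be tame words of reach at most $X$ with $y[b]\ne y'[b]$ for some $b$.
For almost all $r$, there is a machine of small width that on $y$ signals only at time $|y|$, signals at most once on any input, and never signals on a word with prefix $y'$.
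\end{corollary}
\begin{proof}
Fix an outcome of the tester for $(y,b)$ that does not accept while reading $y'$, and an outcome of the tester for $(y',b)$ that does not accept while reading $y$.
Run both, and signal when the first accepts unless the second has accepted by then.
\end{proof}

A \emph{sample} $P$ is a set of pairs $(o,a)$, where $o\ge0$ is an \emph{offset} and $a$ is a letter.
It \emph{matches} at a position $j$ of $T$ if $j+o<|T|$ and $T[j+o]=a$ for all $(o,a)\in P$.
We denote the set of these positions by $\Occ(P)$.
Define the small integers
\[k=\lceil2B^3\ln(n+2)\rceil\qquad\text{and}\qquad K=B+1+B(f+2)k.\]

\begin{lemma}[Detector]\label{lem:detector}
Let $V=T[a\dd a')$ have length at most $X$ and contain $K$ disjoint fragments of length $\lambda\ge1$, called \emph{pieces}, none of which lies within a long run of the word $V$.
There are a time $\tau\le a'$ and a set $\Pi$ of $k$ starting positions of pieces that end by time $\tau$, with the following property.

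Assign to every $p\in\Pi$ a non-empty sample $P_p$ that matches at $p$ and has at most $B^2$ pairs, with offsets below $\lambda$.
For almost all $r$, there is a machine of small width, some of whose register values are called \emph{idle}, that behaves as follows on $T$.
\begin{enumerate}
\item If $V$ occurs at position $a+d$ with $r\mid d$, then, whatever its register at time $a+d$, the machine signals at time $\tau+d$ and is idle at that time.
\item If it is idle at time $s$ and signals at time $s'>s$, then there are $p\in\Pi$ and $j\in\Occ(P_p)$ such that $j\equiv p\pmod r$ and $[j\dd j+\lambda)\subseteq[s\dd s')$. Moreover, if $T[p\dd\tau)$ occurs at $j$, then $s'=j+\tau-p$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Choice of stages.}
Apply Proposition~\ref{prp:main}(c) to $V$.
If a piece other than the first one does not lie within one interval of the cover, then the interval containing its start ends inside it. This happens for at most $B$ pieces.
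No piece lies within a long run, so some zone $[z_0\dd z_1]$ contains at least $(f+2)k$ pieces.

Set $s_0=z_0$. Given $s_{h-1}$, let $p_h$ be the start of the first piece that begins at or after $s_{h-1}$, and let $s_h\ge p_h+\lambda$ be the least time such that $T[s_{h-1}\dd s_h)$ is tame.
This time exists and is at most the end of the $(f+1)$st piece after the one at $p_h$.
Otherwise, by Lemma~\ref{lem:wild}(a), these $f+1$ pieces would be covered by $f$ long runs of $V$, whereas each of them would contain the last position of such a run.
We thus obtain $s_0<s_1<\dots<s_k\le z_1$, and we set $\tau=s_k$ and $\Pi=\{p_1,\ldots,p_k\}$.
These choices depend neither on $r$ nor on the samples.

\emph{The machine.}
An \emph{attempt} consists of $k$ consecutive stages.
Stage $h$ runs the tester for the word $T[s_{h-1}\dd s_h)$ and the position in it of a uniformly random pair of $P_{p_h}$.
When a stage accepts, the next one starts, and when the last one accepts, the machine signals.
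The stages use independent random choices, which we fix below.
The beacon of the zone runs permanently alongside. Whenever it signals in the phase of $z_0$, the current attempt is abandoned and a new one starts.
The machine is idle when no attempt is in progress.
Its width is small, and (a) follows from the definition of a beacon and Lemma~\ref{lem:tester}(b).

\emph{Soundness.}
Stage $h$ always starts in the phase of $s_{h-1}$.
If it starts at time $x$, we call it \emph{faithful} if the first signal of its locator is at time $x+s_h-s_{h-1}$ and $P_{p_h}$ matches at $j=x+p_h-s_{h-1}$.
Whether it is faithful is determined by $x$, and hence does not depend on its own random choices.
An unfaithful stage accepts with probability at most $1-\frac{1}{2B^3}$.
So an attempt started at a fixed time succeeds without any faithful stage with probability at most $(1-\frac1{2B^3})^k\le\frac1{n+2}$.
There are at most $n+1$ starting times, so we can fix the random choices so that every successful attempt on $T$ has a faithful stage.

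That stage provides $p=p_h$ and $j$ for (b).
If $T[p\dd\tau)$ occurs at $j$, then the later stages read the same letters in the same phases as in $V$, so the attempt ends at time $j+\tau-p$.
\end{proof}

\section{Machines for Runs}\label{sec:runs}
Let $D=(K+2)(f+2)$. Throughout this section, we assume the following \emph{periodic setting}:
\begin{itemize}
\item $T[\alpha\dd\beta)$ has smallest period $\pi$;
\item $\lambda$ is an integer with $2\pi\le\lambda\le G^2\pi$, and $\Delta=D\lambda\le X$;
\item $P$ is a sample with at most $\log n$ pairs and offsets below $\lambda$, which matches at some $p\in[\alpha\dd\beta-\Delta]$.
\end{itemize}
By~\eqref{eq:small}, we have $\Delta<E\pi/2<r\pi$.
A position is \emph{regular} if $T[p\dd p+\Delta)$ occurs there.

\begin{lemma}[Trigger]\label{lem:trigger}
There are a time $\tau\in(\beta-\Delta\dd\beta]$ and a set $\Pi\subseteq(\beta-\Delta\dd\tau)$ of $k$ positions with the following property.
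Let $e\in(\beta\dd|T|]$ be such that $T[\beta\dd e-1)$ is covered by at most $f$ fragments with periods smaller than $\pi$.
For almost all $r$, there is a machine $\Det$ of small width such that:
\begin{enumerate}
\item If $h\ge0$ and $\beta-\Delta-hr\pi\ge\alpha$, then, whatever its register at time $\beta-\Delta-hr\pi$, the machine signals at time $\tau-hr\pi$ and is idle at that time.
\item If $\Det$ is idle at time $s$ and signals at time $s'>s$, then there are $p'\in\Pi$ and $j\in\Occ(P)\cap[s\dd s')$ with $j\equiv p'\pmod r$.
If $j$ is regular, then $s'=j+\tau-p'$.
If $j\ge\alpha$ and $s'\le e$, then $j=p'-hr\pi$ and $s'=\tau-hr\pi$ for some $h\ge0$.
\end{enumerate}
All elements of $\Pi$ are congruent to $p$ modulo $\pi$ and are at least $\beta-\Delta+2f\pi+1$.
\end{lemma}
\begin{proof}
Let $w=T[p\dd p+\pi)^\infty$ and $\Lambda=\pi\cdot\max(\lceil\lambda/\pi\rceil,2f+4)\le(f+2)\lambda$.
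Let $V$ be the fragment of length $K\Lambda$ that starts at a position congruent to $p$ modulo $\pi$ and ends at a time in $(\beta-\pi\dd\beta]$.
Since $\Delta\ge K\Lambda+(2f+2)\pi$, it starts at or after $\beta-\Delta+2f\pi+1$.
Cut $V$ into $K$ pieces of length $\Lambda$.
The long runs of $V$ have periods smaller than $\pi$, so they contain no piece by Fact~\ref{fct:overlap}.
Lemma~\ref{lem:detector} yields $\tau$ and $\Pi$.

Next, we choose a sample $Q_0$ that agrees with $w$ and has offsets in $[0\dd2\pi)$.
Starting with the $\pi$ distinct shifts of $w$, repeatedly pick an offset at which the remaining shifts disagree and keep those with the less frequent letter.
After at most $\log\pi$ steps, one shift remains.
Translating the chosen offsets modulo $\pi$ gives a set of at most $\log\pi$ offsets on which $w$ differs from each of its other shifts. We put these offsets and the offset $0$ into $Q_0$.
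For each of the at most $f$ periods $\pi'<\pi$ in the assumption, we also add offsets $o<\pi$ and $o+\pi'$ with $w[o]\ne w[o+\pi']$.
Let $Q$ be the union of $P$ and the $f+2$ copies of $Q_0$ shifted by $0,2\pi,\ldots,2\pi(f+1)$.
We apply Lemma~\ref{lem:detector} with $Q$ assigned to every piece, and we exclude the primes that divide $\pi$.

Everything follows from that lemma except for the last claim of (b).
There, $[j\dd j+\Lambda)\subseteq[\alpha\dd e)$.
The latter interval splits into $[\alpha\dd\beta)$, at most $f$ parts with periods smaller than $\pi$, and its last position.
Hence, one of the $f+2$ blocks of length $2\pi$ carrying the copies of $Q_0$ lies in a single part.
By the choice of $Q_0$, this part is $[\alpha\dd\beta)$, and $j\equiv p\pmod\pi$.
So $j\equiv p'\pmod{r\pi}$ and $j<\beta<p'+r\pi$, which gives $j=p'-hr\pi$ with $h\ge0$.
Then $T[p'\dd\tau)$ occurs at $j$, and thus $s'=\tau-hr\pi$.
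\end{proof}

Suppose now that $\beta<|T|$ and $T[\beta]\ne T[\beta-\pi]$.
The \emph{exit} is the least time $e>\beta$ such that $T[\tau\dd e)$ is tame, if there is one.
It exists if $T$ is tame.

\begin{lemma}[Exit]\label{lem:exit}
If the exit $e$ exists, then, for almost all $r$, there is a machine $\Exit$ of small width such that:
\begin{enumerate}
\item whatever its register at time $\beta-\Delta$, it signals at time $e$;
\item if it is started at time $s\le\beta-\Delta$ and signals before $e$, then some non-regular $j\in\Occ(P)\cap[s\dd\alpha)$ is congruent modulo $r$ to an element of $\Pi$;
\item whatever its register at time $\beta-\Delta$, if it signals at time $s'>e$, then some non-regular $j\in\Occ(P)\cap[\tau\dd s')$ is congruent modulo $r$ to an element of $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The word $y=T[\tau\dd e)$ is tame, and its reach is at most $\beta-\tau<\Delta$.
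By Lemma~\ref{lem:wild} applied to $y$, the fragment $T[\beta\dd e-1)$ is covered by at most $f$ runs of $y$ with periods at most $2\Delta/E<\pi$.
So Lemma~\ref{lem:trigger} provides a machine $\Det$.

Consider the periodic continuation of $T[\alpha\dd\beta)$, read from position $\tau$ and truncated to length $\beta-\tau+2f\pi+1\le\Delta$.
Its long runs have periods smaller than $\pi$, so they are shorter than $2\pi$.
By Lemma~\ref{lem:wild}(a), it has a tame prefix $y'$ longer than $\beta-\tau$.
The words $y$ and $y'$ differ at position $\beta-\tau$; let $\Dis$ be the machine of Corollary~\ref{cor:disc} for them.

The machine $\Exit$ runs $\Det$, restarts $\Dis$ at every signal of $\Det$, and emits the signals of $\Dis$. Initially, $\Det$ is idle and $\Dis$ is not running.
By Lemma~\ref{lem:trigger}, $\Det$ signals at time $\tau$ and at no time in $(\tau\dd e]$. This proves (a).

Consider a signal of $\Det$ with $j$ and $p'$ as in Lemma~\ref{lem:trigger}(b).
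If $j$ is regular, then the signal is followed by $y'$, because $\tau-p'+|y'|\le\Delta$, and so the copy of $\Dis$ that it starts never signals.
For (b), note that $j\ge\alpha$ implies $j=p'-hr\pi$. This position is regular if $h\ge1$, and $h=0$ corresponds to the copy of $\Dis$ that signals at time $e$. Hence, $j<\alpha$.
For (c), the responsible signal of $\Det$ comes after $\tau$, when $\Det$ was idle, so $j\ge\tau$.
\end{proof}

\section{Hierarchy of Samples}\label{sec:hierarchy}
This section is combinatorial and does not involve $r$.
Let $i\ge7$ and $X<|T|\le G^i$, and put $I_0=[0\dd|T|-X]$.
For a \emph{scale} $\ell\in\{1,G,\ldots,G^{i-4}\}$, define
\[\lambda_\ell=2\ell(\lfloor\log n\rfloor+2)\qquad\text{and}\qquad\Delta_\ell=D\lambda_\ell.\]
Note that $\lambda_\ell+\Delta_\ell\le X$ and $E\ell\le X$.
A set is \emph{$(\ell,m)$-sparse} in an interval $I$ if it has at most $m$ elements in every subinterval of $I$ of size at most $\ell$.

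\subsection{Light and Heavy Matches}
A sample $P$ is \emph{$\ell$-admissible} if its offsets are smaller than $2\ell|P|$ and $1\le|\Occ(P)|\le|T|/2^{|P|}$.
In that case, $|P|\le\log n$, and $P$ is admissible at all larger scales.
Let $\rho=2\ell(|P|+1)\le\lambda_\ell-\ell$. The \emph{context} of a match $j$ is $T[j\dd j+\rho)$.

A match $j$ is \emph{light} at scale $\ell$ if, for some $o<\rho$, the sample $P\cup\{(o,T[j+o])\}$ has at most half as many matches as $P$.
We call such a sample a \emph{refinement} for $j$. It is $\ell$-admissible, and all its matches are light matches of $P$.
A match that is not light and whose context fits in $T$ is \emph{heavy}.

At every offset, a heavy match has the letter shared by more than half of the matches. Consequently, all heavy matches have the same context.
If its smallest period $\pi$ exceeds $\ell$, then heavy matches are more than $\ell$ apart.
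If $\pi\le\ell$, we call a heavy match $j$ \emph{deep} if $T[j\dd j+\Delta_\ell)$ has period $\pi$.

\begin{fact}\label{fct:heavy}
If $\pi\le\ell$ and $j\in I_0$ is heavy but not deep, then there is a light match in $(j\dd j+\Delta_\ell]$.
\end{fact}
\begin{proof}
Let $\beta\in[j+\rho\dd j+\Delta_\ell)$ be the first position at which the period $\pi$ breaks.
Let $j'$ be the least integer with $j'\equiv j\pmod\pi$ and $j'+\rho>\beta$.
The offsets of $P$ are below $\rho-2\ell$, so $P$ matches at $j'$.
The context of $j'$ fits in $T$ and contains positions $\beta-\pi$ and $\beta$, so it does not have period $\pi$. Hence, $j'$ is light.
\end{proof}

\subsection{Landmarks}
A \emph{landmark} is a place at which a machine will stop. It \emph{watches} some sets of positions, which are the potential causes of false signals.
Some watched positions are \emph{ready}, and each ready position has a refinement whose matches all belong to the same watched set.
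There are three types of landmarks.
\begin{itemize}
\item A \emph{crowd landmark} has $K$ samples of equal size and watches $\Occ(P)$ for each of them. At scale $\ell$, the ready positions are the matches that are light at scale $\ell$.
\item The \emph{root landmark} is treated in the same way, but its only sample is empty.
\item A \emph{run landmark} has one sample $P$ and watches the set of matches of $P$ that are light at the scale at which the landmark was created. All of them are ready at this and all larger scales.
\end{itemize}
An \emph{obstacle} for a landmark at scale $\ell$ is an interval of one of two kinds, and it gives rise to a new landmark.
\begin{itemize}
\item A \emph{crowd} is an interval $[p_0\dd p_K]$, where $p_0<\dots<p_K$ are ready positions of one watched set, consecutive ones are at least $\lambda_\ell$ apart, and $p_K-p_0<G\ell$.
It gives rise to a crowd landmark whose samples are the refinements for $p_0,\ldots,p_{K-1}$.
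\item For a crowd landmark or the root landmark, $[p\dd p+\ell]$ is also an obstacle if $p$ is a deep match of one of its samples $P$. It gives rise to a run landmark with sample $P$.
\end{itemize}
Every set watched by the new landmark is contained in a set watched by the old one.

\begin{lemma}\label{lem:sparse}
Suppose that the sets watched by a landmark are $(\ell,m)$-sparse in $I\subseteq I_0$ and that $I$ contains no obstacle for it at scale $\ell$.
Then these sets are $(G\ell,m')$-sparse in $I$ for some $m'\le B^{\Oh(1)}\cdot(m+G)$.
\end{lemma}
\begin{proof}
Consider a watched set and a subinterval $H\subseteq I$ of size at most $G\ell$.
The ready positions in $H$ are covered by $K$ intervals of size $\lambda_\ell$, because a greedy choice would otherwise produce a crowd.
This settles the case of a run landmark.
For the other types, it remains to count heavy matches.
If their context has smallest period above $\ell$, then there are at most $G$ of them in $H$.
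Otherwise, a heavy match $j$ with $[j\dd j+\Delta_\ell]\subseteq H$ is not deep, so it is followed by a light match in $H$ within distance $\Delta_\ell$ by Fact~\ref{fct:heavy}.
All matches in $H$ then lie in $K+1$ intervals of size $\lambda_\ell+\Delta_\ell=B^{\Oh(1)}\ell$.
\end{proof}

The hierarchy can be built in two directions. The forward one yields locators, and the backward one yields zones.

\begin{construction}\label{con:split}
The procedure $\Split(I,\gamma,\ell)$ takes an interval $I$, a landmark $\gamma$, and a power $\ell$ of $G$.
We call it with $I_0$, the root landmark, and $\ell=1$.
\begin{itemize}
\item If $\ell=G^{i-3}$, it outputs $I_\gamma:=I$.
\item Otherwise, if $I$ contains no obstacle for $\gamma$ at scale $\ell$, it calls $\Split(I,\gamma,G\ell)$.
\item Otherwise, in the \emph{forward} direction, it picks an obstacle in $I$ with the largest left endpoint $x$ and sets $I'=\{h\in I:h\le x\}$.
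In the \emph{backward} direction, it picks one with the smallest right endpoint $x$ and sets $I'=\{h\in I:h\ge x\}$.
It creates the corresponding landmark $\gamma'$, records the obstacle as $O_{\gamma'}$, and calls $\Split(I',\gamma',\ell)$ and $\Split(I\setminus I',\gamma,G\ell)$.
\end{itemize}
\end{construction}

Let $m=G^{1.1}$.

\begin{lemma}\label{lem:split}
In each direction, the intervals $I_\gamma$ partition $I_0$, and there are at most $B$ of them.
In every call $\Split(I,\gamma,\ell)$, the sets watched by $\gamma$ are $(\ell,m)$-sparse in $I$; in particular, each has at most $G^3m$ elements in $I_\gamma$.
For a non-root landmark, $I_\gamma$ ends at the left endpoint of $O_\gamma$ in the forward direction and begins at its right endpoint in the backward direction.
\end{lemma}
\begin{proof}
The interval $I\setminus I'$ contains no obstacle, so Lemma~\ref{lem:sparse} applies whenever the scale grows.
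A new landmark inherits sparsity from the old one.
We start with $(1,1)$-sparsity, and the scale grows at most $t$ times, so the second parameter stays below $G\cdot B^{\Oh(t)}\le m$ by~\eqref{eq:small}.

Let the \emph{depth} of a landmark with samples of size $d$ be $2d+1$ for a run landmark and $2d$ otherwise.
A new landmark is deeper than the one it comes from, and depths are at most $2\log n+1$.
A leaf of the recursion is determined by the number of landmarks created on its path at each scale, so there are at most $(2\log n+2)^t\le B$ leaves.
Finally, a landmark always keeps the end of its interval that touches its own obstacle.
\end{proof}

The next two lemmas show that the machines of Sections~\ref{sec:detect} and~\ref{sec:runs} apply to landmarks, and that few positions can mislead them.

\begin{lemma}\label{lem:crowd}
Let $\gamma$ be a crowd landmark created at scale $\ell$ from $p_0,\ldots,p_K$.
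Then $V=T[p_0\dd p_K)$ with the pieces $T[p_h\dd p_h+\lambda_\ell)$ for $h<K$ satisfies the assumptions of Lemma~\ref{lem:detector}.
The samples of $\gamma$ have at most $G^6$ matches in $I_\gamma\cup O_\gamma$ in total.
\end{lemma}
\begin{proof}
We have $|V|<G\ell\le X$, so the long runs of $V$ have periods below $\ell/G^2$.
The sample of a piece has offsets below $\lambda_\ell-\ell$.
If the piece at $p_h$ lay within a long run, its sample would thus have at least $G^2>m$ matches in $[p_h\dd p_h+\ell)\subseteq O_\gamma$, contradicting sparsity.
Each of the $K$ samples has at most $G^3m$ matches in $I_\gamma$ and at most $Gm$ in $O_\gamma$.
\end{proof}

\begin{lemma}\label{lem:runlandmark}
Let $\gamma$ be a run landmark created at scale $\ell$ from a deep match $p$ of $P$, and let $T[\alpha\dd\beta)$ be the run extending $T[p\dd p+\Delta_\ell)$, with period $\pi\le\ell$.
With $\lambda=\lambda_\ell$, these data form a periodic setting.
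The sample $P$ has at most $G^6$ non-regular matches in $I_\gamma\cup O_\gamma$.
\end{lemma}
\begin{proof}
The set $\Occ(P)$ is $(\ell,m)$-sparse in the interval in which $\gamma$ was created, which contains $I_\gamma\cup O_\gamma$.
It includes $p,p+\pi,p+2\pi,\ldots$ throughout $O_\gamma$, so $\pi\ge\ell/m$, and hence $2\pi\le\lambda_\ell\le G^2\pi$.

Deep matches are regular.
By Fact~\ref{fct:heavy}, a non-regular match in $I_\gamma$ is therefore at most $\Delta_\ell$ positions before the end of $I_\gamma$ or before a light match in $I_\gamma$ (possibly itself).
There are at most $G^3m$ light matches in $I_\gamma$, so the number of non-regular matches in $I_\gamma\cup O_\gamma$ is $\Oh(G^3m\cdot(\Delta_\ell/\ell)\cdot m)\le G^6$.
\end{proof}

\section{Locators and Beacons in Short Words}\label{sec:short}
\begin{lemma}\label{lem:short}
Let $1\le|T|\le G^i$.
\begin{enumerate}
\item If $T$ is tame, then it has a locator of small width for almost all $r$.
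\item Proposition~\ref{prp:main}(c) holds for $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
A machine that signals in one fixed phase is a locator for any word shorter than $R$, and it is a beacon for any interval of size less than $R$.
This proves the lemma for $i\le6$, and for $|T|\le X$ it follows from the inductive hypothesis.
In the remaining case, we apply Construction~\ref{con:split}.

A crowd landmark $\gamma$ is given the machine of Lemma~\ref{lem:detector}, with its time $\tau$ and set $\Pi$.
A run landmark whose exit $e$ exists is given the machine of Lemma~\ref{lem:exit}.
The \emph{suspects} of $\gamma$ are the at most $G^6$ positions counted in Lemma~\ref{lem:crowd} or Lemma~\ref{lem:runlandmark}.
We exclude every prime that divides a non-zero difference between a suspect of $\gamma$ and an element of its set $\Pi$.
Over all landmarks, this excludes at most $BkG^6\log n$ primes.
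For the root landmark, every position is watched, so $|I_\gamma|\le G^3m<R$.

(a) We use the forward direction. Suppose that we have located a time $s\in I_\gamma$; initially, $s=0$.
We show how to locate a time in $(\max I_\gamma\dd|T|]$ that does not depend on $r$.
\begin{itemize}
\item If $\gamma$ is the root landmark, then the phase alone takes us to $\max I_\gamma+1$.
\item If $\gamma$ is a crowd landmark, then $s\le p_0$. We start its machine idle at time $s$. It signals at time $\tau>p_0$.
By Lemma~\ref{lem:detector}(b), an earlier signal would yield a suspect $j\equiv p\pmod r$ with $p\in\Pi$ and $j\ne p$, which we have excluded.
\item If $\gamma$ is a run landmark, then $s\le p\le\beta-\Delta_\ell$.
As $T$ is tame and $|T|-p\ge X\ge E\pi$, we have $\beta<|T|$, and the exit $e$ exists.
By Lemma~\ref{lem:exit}(b), a signal before $e$ would yield a suspect in $[s\dd\alpha)$, hence outside $\Pi$, that is congruent to an element of $\Pi$. So the first signal is at time $e$.
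\end{itemize}
After at most $B$ steps, we reach a time $s>|T|-X$.
The word $T[s\dd)$ is tame and shorter than $X$, so, unless it is empty, the inductive hypothesis provides the last locator.
The machines run one after another, so their total width is small.

(b) We use the backward direction.
The times in $(|T|-X\dd|T|]$ are covered by applying the inductive hypothesis to the last $X$ letters.
Here and below, a beacon in a fragment is also a beacon in $T$, because it works from any register, and a long run of a fragment extends to a long run of $T$.
It remains to cover each $I_\gamma\setminus\{0\}$.
\begin{itemize}
\item For the root landmark, this interval is a zone, since its size is less than $R$.
\item For a crowd landmark, $[\tau\dd\max I_\gamma]\supseteq I_\gamma$ is a zone.
Indeed, its machine signals at time $\tau$ from any register and is idle then. A later signal within the zone would yield a suspect $j\ge\tau$ congruent to an element of $\Pi$.
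\item For a run landmark, $I_\gamma$ lies to the right of $p$.
The times in $(p\dd\beta]$ are covered by one long run if $\beta-p\ge E\pi$, and by the inductive hypothesis otherwise, as $E\pi\le X$.
The times after $\beta$ and before the exit (all times after $\beta$ if there is no exit) are covered by $f$ long runs by Lemma~\ref{lem:wild}(a).
If the exit satisfies $e\le\max I_\gamma$, then $[e\dd\max I_\gamma]$ is a zone by Lemma~\ref{lem:exit}(a) and~(c), because the position $j\ge\tau>p$ in (c) would be a suspect outside $\Pi$.
\end{itemize}
The total number of intervals is small, and none of them depends on $r$.
\end{proof}

\section{Locators and Probes in Words of Bounded Reach}\label{sec:finish}
It remains to prove parts (a) and (b) of Proposition~\ref{prp:main}.
Let $v$ have reach $g\le G^i$.
Lemma~\ref{lem:short} provides a locator for $v[0\dd g)$; if $g=0$, no locator is needed.
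If $g\le|v|-2$, we take $\alpha$, $\beta$, and $\pi$ from Lemma~\ref{lem:tail} and set $\lambda=2\pi$ and $\Delta=D\lambda$.
Since $\pi\le2(g+1)/E$, we have $6\pi\le\Delta\le X$.
There are three cases.
\begin{enumerate}[label=(\arabic*)]
\item $g=|v|-1$, so $v[g\dd)$ is a single letter.
\item $\beta-g<\Delta$. Then $v[g\dd)$ has reach at most $X$ by Lemma~\ref{lem:tail}(b).
\item $\beta-g\ge\Delta$. Then $T=v$, $P=\emptyset$, and $p=g$ form a periodic setting.
\end{enumerate}

\subsection{Locators}
\begin{proof}[Proof of Proposition~\ref{prp:main}(a)]
Let $v$ be tame. We first locate time $g$.
In cases (1) and (2), the inductive hypothesis provides a locator for $v[g\dd)$.
In case (3), we have $v[\beta]\ne v[\beta-\pi]$ by Lemma~\ref{lem:tail}(c), and the exit $e$ exists.
We start the machine of Lemma~\ref{lem:exit} at time $g$. As $g\ge\alpha$, its first signal is at time $e$.
The word $v[e\dd)$ is empty, or it is tame and has reach at most $6\pi\le X$, so we finish by the inductive hypothesis.
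\end{proof}

\subsection{Probes}
\begin{proof}[Proof of Proposition~\ref{prp:main}(b)]
Let $y$ and $y'$ be as in the definition of a probe.
We run the locator for $v[0\dd g)$ together with a timer modulo a random prime.
At the first signal, we stop the timer, keep its value, and start a second machine.
If on $y'$ this does not happen at time $g$, then the final registers differ with probability at least $\frac12$.
So assume that the second machine starts at time $g$ on both words.
In cases (1) and (2), it is a $B$-probe for $v[g\dd)$, and we are done.

\emph{The second machine in case (3).}
By Lemma~\ref{lem:tail}(a), we can take the trigger $\Det$ of Lemma~\ref{lem:trigger} with $e=|v|$. We start it idle at time $g$.
On $v$, all its signals are at times $\tau-hr\pi$ with $h\ge0$, and those with $\beta-\Delta-hr\pi\ge g$ do occur.
Since $\Delta<r\pi$, the signals on $v$ form an arithmetic progression $t_1<\dots<t_z=\tau$ with difference $r\pi$.

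The word $v[\tau\dd)$ has reach at most $X$, so it has a $B$-probe $\mathcal{P}$.
Let $\xi$ be the register of $\mathcal{P}$ after it reads $r\pi$ letters of the periodic continuation of $v[\alpha\dd\beta)$ from position $\tau$.
Let $q$ and $q'$ be random primes, independent of each other and of $\mathcal{P}$.
Alongside $\Det$, we run a timer modulo $q$, the machine $\mathcal{P}$, and a counter modulo $q'$.
The first signal of $\Det$ is \emph{expected} if the timer shows $(t_1-g)\bmod q$.
A later signal is expected if the timer shows $r\pi\bmod q$ and the register of $\mathcal{P}$ is $\xi$.
At an expected signal, we increment the counter and restart the timer and $\mathcal{P}$.
At an unexpected signal, we set a flag and freeze the whole register forever.
The width is small.

\emph{Analysis.}
Let $t_1,t_2,\ldots$ and $t'_1,t'_2,\ldots$ be the signal times of $\Det$ on $y$ and $y'$, with missing ones set to $\infty$. They do not depend on the random choices, and $t_{z+1}>|v|$.
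Let $h$ be the first index with $t_h\ne t'_h$, or $\infty$ if there is none.
With probability at least $\frac1{2B}$, both of the following events hold:
\begin{itemize}
\item if $h$, $t_h$, and $t'_h$ are finite, then $t_h\not\equiv t'_h\pmod q$;
\item if $\mathcal{P}$ is started at time $\tau$, then its registers on $y$ and $y'$ differ at time $\min(t_{z+1},|y|)$.
\end{itemize}
Fix such $q$ and $\mathcal{P}$. Let $N$ and $N'$ be the numbers of expected signals on $y$ and $y'$ before freezing. By construction, $N\ge z$.
If $N\ne N'$, then the counters differ with probability at least $\frac12$ over $q'$.

Suppose that $N=N'$. By the first event, the $h$th signal cannot be expected on both words, so $h>N\ge z$.
In particular, $\mathcal{P}$ is restarted at time $\tau$ on both words.
If $h=z+1$, then $N=z$, and either exactly one of the two computations freezes or both freeze with different timers.
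If $h>z+1$, then $t_{z+1}=t'_{z+1}$, and the registers of $\mathcal{P}$ differ at time $\min(t_{z+1},|y|)$.
They cannot both equal $\xi$, so $N=z$ again, and these registers are part of the final registers.

In all cases, the final registers differ with probability at least $\frac1{4B}$.
\end{proof}

Together with Lemma~\ref{lem:short}(b), this completes the inductive step, and hence the proofs of Proposition~\ref{prp:main} and Theorem~\ref{thm:main}.

\end{document}
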